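\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathsf d}
\newcommand{\hd}{\hat{\mathsf d}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{PolExp growth for automorphisms of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the fundamental group of a compact special cube complex, and let $\varphi$ be any automorphism of $G$. We show that, for each $g\in G$, the word length and the conjugacy length of $\varphi^n(g)$ both grow like some $n^d\lambda^n$, where $d$ is an integer and $\lambda\geq1$ is an algebraic integer.

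For coarse-median preserving automorphisms, and for all automorphisms of right-angled Coxeter groups, it follows that conjugacy classes have only finitely many growth rates. This settles a question left open by Fioravanti.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\varphi$ be an automorphism of a finitely generated group $G$. Write $|g|$ for the word length of $g\in G$, and $\|g\|$ for the smallest length of a conjugate of $g$. We are interested in how fast $|\varphi^n(g)|$ and $\|\varphi^n(g)\|$ increase with $n$.

In free abelian groups, surface groups and free groups, the answer is always a polynomial times an exponential (see \cite{Lev} for the free case). Coulon, Hilion, Horbez and Levitt \cite{CHHL} have extended this to toral relatively hyperbolic groups. Some assumption on $G$ is necessary. Intermediate growth occurs in finitely generated groups \cite{Cou}, and in finitely presented groups polynomially bounded growth need not be polynomial \cite[Example 2.8]{Fio2}.

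We study \emph{special groups} \cite{HW}, that is, fundamental groups of compact special cube complexes. They include right-angled Artin groups and, up to finite index, right-angled Coxeter groups. Many of them are far from being relatively hyperbolic. The best results in this setting are due to Fioravanti \cite{Fio}. He proves that the stretch factor of any automorphism is a weak Perron number, and that growth is at most polynomial when this factor is $1$. This does not determine the growth of individual elements. For coarse-median preserving automorphisms he shows more: a conjugacy class either has one of finitely many growth rates $n^d\lambda^n$ with $\lambda>1$, or is bounded by a fixed polynomial. He leaves open whether the slow classes grow exactly polynomially, and whether they have finitely many growth rates.

\begin{defi}[PolExp growth]
We write $f\asymp g$ if each of the two quantities is bounded by an affine function of the other. A sequence $f:\N\to\R_+$ has \emph{PolExp growth} if $f(n)\asymp n^d\lambda^n$ for some $d\in\N$ and some algebraic integer $\lambda\geq1$.
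\end{defi}

\begin{theo}\label{main}
Let $G$ be a special group and $\varphi\in\Aut(G)$. For every $g\in G$, the sequences $\|\varphi^n(g)\|$ and $|\varphi^n(g)|$ have PolExp growth.

Moreover, so does $|\alpha^n\beta^{-n}|$, for any two elements $\alpha,\beta$ of the mapping torus $G\rtimes_\varphi\Z$ with the same positive image in $\Z$.
\end{theo}

\begin{coro}\label{finite}
Let $\varphi$ be a coarse-median preserving automorphism of a special group, or any automorphism of a right-angled Coxeter group. There is a finite set of pairs $(d,\lambda)$ such that every conjugacy class grows like one of the corresponding sequences $n^d\lambda^n$.
\end{coro}

Section \ref{further} extends Theorem \ref{main} to virtually special groups, with a restriction in the case of conjugacy classes. We do not prove that the number of growth rates is finite for every automorphism of a special group.

\medskip

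The elements $\alpha^n\beta^{-n}$ are the \emph{double palangres} of \cite{CHHL}. Our proof is built on the main idea of that paper. One proves the statement about palangres together with the one about conjugacy classes, and one controls cancellation by showing that the projection of a palangre to an invariant subgroup is again a palangre. Two difficulties arise in special groups. The first is that this last assertion is false.

\begin{exam}
Let $G=(F\times\langle z\rangle)*\langle c\rangle$, with $F$ free. Let $\varphi$ fix $z$ and $c$ and send $h\in F$ to $\psi(h)z^{\chi(h)}$, where $\psi\in\Aut(F)$ and $\chi:F\to\Z$ is a homomorphism. The projection of $\varphi^n(h)$ to $P=\langle z,c\rangle$ is $z^{k_n}$, with $k_n=\sum_{j<n}\chi(\psi^j(h))$. This sequence may oscillate exponentially, although $\varphi$ is the identity on $P$.
\end{exam}

We therefore work with a larger class of sequences, called \emph{lines}, obtained by correcting palangres with a linear recurrence in an abelian subgroup. Projections of lines turn out to be lines. Distances between lines may oscillate, but the oscillation disappears from the quantities in Theorem \ref{main}.

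The second difficulty is that JSJ decompositions do not suffice. An automorphism may have infinite order on a rigid vertex group, inside which product subgroups overlap in a complicated way. We cone off these subgroups and show that $\varphi$ has bounded orbits on each rigid vertex group in the resulting hyperbolic graph. A recurrence argument (Theorem \ref{twins}) converts this boundedness into a connected $\varphi$-invariant network of subgroups. The network plays the role that the JSJ tree has in \cite{CHHL}.

\medskip

Several other ideas are borrowed. Induction through maximal product subgroups comes from \cite{Fio}. The geometry of the cone-off follows \cite{BHS,HS,Gen}, and limiting trees for actions on such graphs are used in \cite{GH}. Twisted products, and the device of encoding them with an extra free generator, already appear in \cite{LL}. We use the results of \cite{CHHL} on hyperbolic groups, surfaces and free products as black boxes.

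Section \ref{lines} defines lines and states the theorem that we prove by induction. Section \ref{products} treats direct products. Parts \ref{oneended} and \ref{infends} deal with irreducible groups, according to whether they are relatively one-ended or not. Part \ref{partfurther} contains the proof of Corollary \ref{finite}.

\section{Lines and gates}\label{lines}

\subsection{Growth types}

A sequence $f$ has PolExp growth \emph{on average} if $f(n)+\dots+f(n+r)$ has PolExp growth for some $r$. A \emph{recurrence} is a sequence in a finite-dimensional real vector space which is annihilated by a monic integer polynomial in the shift operator.

\begin{lemm}\label{average}
\begin{enumerate}
\item The norm of a recurrence has PolExp growth on average.
\item PolExp growth on average is preserved by $\asymp$ and by finite sums. It holds for $f$ if, for some $k$, it holds for each sequence $n\mapsto f(kn+i)$ with $0\le i<k$.
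\item If $f$ has PolExp growth on average, then $n+\sum_{l\le n}f(l)$ has PolExp growth. So does $f$ itself, provided that $f(n+1)\asymp f(n)$.
\end{enumerate}
\end{lemm}

\begin{proof}
If $(u_n)$ is a recurrence of order $r+1$, then $(u_n,\dots,u_{n+r})=M^nv$ for an integer matrix $M$. The Jordan form of $M$ gives (1). The rest is elementary.
\end{proof}

\subsection{Special groups}

Let $A=A_\Gamma$ be a right-angled Artin group with its word metric $\dd$, viewed as the vertex set of a CAT(0) cube complex. Hyperplanes are labelled by vertices of $\Gamma$, and crossing hyperplanes have adjacent labels. We write $\cH(x,y)$ for the set of hyperplanes separating $x$ from $y$, and $I(x,y)$ for the union of all geodesics from $x$ to $y$.

If $C$ is convex, $\cW(C)$ is the set of hyperplanes crossing $C$, and $\pi_C$ is the nearest-point projection, or \emph{gate}. One has $\cH(\pi_Cx,\pi_Cy)=\cH(x,y)\cap\cW(C)$. If $\cH(z,z')\subset\cW(C)$ and $p,p'$ are the gates of $z,z'$, then
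\begin{equation}\label{rect}
z^{-1}z'=p^{-1}p'=u,\qquad p^{-1}z=p'^{-1}z'=w,
\end{equation}
where every letter of $w$ is adjacent in $\Gamma$ to every letter of $u$.

A group is special if and only if it embeds in some $A$ as a \emph{convex-cocompact} subgroup, meaning that it acts cocompactly on a convex subset. Such a subgroup is undistorted, and its conjugacy length satisfies $\|g\|\asymp\lim_m\dd(1,g^m)/m$. For $P$ convex-cocompact, $\pi_P$ denotes the gate to a $P$-cocompact convex set. We regard it as a map to $P$, defined up to bounded error. We write $x\approx y$ for sequences at bounded distance from each other.

We use the following standard facts, see \cite{AM,Ser} and \cite[\S2.1]{Fio}.

\begin{itemize}
\item[(F1)] A subgroup $H\le A$ lies in a smallest subgroup of the form $gA_\Delta g^{-1}$ with $\Delta\subset\Gamma$. We call $\Delta$ the \emph{support} of $H$, and $|\Delta|$ its \emph{rank}. The normalizer of $A_\Delta$ is $A_\Delta\times A_{\Delta^\perp}$, where $\Delta^\perp$ is the common link. Roots are unique in $A$, and $A_\Delta$ is closed under roots.

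\item[(F2)] Let $G$ be convex-cocompact. Its \emph{parabolic} subgroups are the groups $G\cap gA_\Delta g^{-1}$. They are convex-cocompact, form finitely many conjugacy classes, and are closed under intersections and normalizers. Proper parabolic subgroups have smaller rank. Centralizers in $G$ are convex-cocompact.

\item[(F3)] Let $H\le A_\Delta$ be convex-cocompact with support $\Delta=\Delta_1*\dots*\Delta_r$, where no $\Delta_i$ is a join. The projections $H_i\le A_{\Delta_i}$ are convex-cocompact, and $H$ has finite index in $\prod H_i$. We call the $H_i$ the \emph{factors} of $H$, and say that $H$ is \emph{irreducible} if $r=1$.

\item[(F4)] If $H\le A$ is not cyclic and its support is not a join, then every nontrivial normal subgroup of $H$ has the same support and has trivial centralizer in $H$. This follows from (F1) and the centralizer theorem of \cite{Ser}.
\end{itemize}

\subsection{Lines}

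Let $G$ be convex-cocompact and $\varphi\in\Aut(G)$. Let $E=G\rtimes\langle t\rangle$, with $tgt^{-1}=\varphi(g)$, and let $\deg:E\to\Z$ be the projection. The \emph{flow line} of an element $\beta$ of degree $1$ is the sequence $[\beta]_n=t^n\beta^{-n}\in G$. Note that $\dd([\alpha]_n,[\beta]_n)\asymp|\alpha^n\beta^{-n}|$.

\begin{defi}[Line]
A \emph{basic line} of $(G,t)$ is a sequence $x_n=[\beta]_na_n$, where $a_n$ lies in an abelian parabolic subgroup $Z$ normalized by $\beta$ and stays at bounded distance from a recurrence in $Z\otimes\R$. We call $Z$ the \emph{drift group}.

A sequence $x$ is a \emph{line} if, for some $k\geq1$, each subsequence $(x_{kn+i})_n$ is at bounded distance from a basic line of $(G,t^k)$.
\end{defi}

The following three operations will be used freely.

\emph{Passing to a power.} For a basic line, set $g=t^i\beta^{-i}$ and $\beta'=g\beta g^{-1}$. Then $x_{kn+i}=t^{kn}\beta'^{-kn}(ga_{kn+i}g^{-1})g$. Hence $x$ is a line of $(G,t)$ if and only if all the subsequences $(x_{kn+i})_n$ are lines of $(G,t^k)$. By passing to a power we mean replacing $t$ by $t^k$ and treating each residue class separately.

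\emph{Changing $t$.} If $t'\in Gt$, left multiplication by $t'^nt^{-n}$ is an isometry for each $n$. It takes lines of $(G,t)$ to lines of $(G,t')$.

\emph{Passing to finite index.} A $\varphi$-invariant subgroup of finite index has the same lines as $G$, up to bounded distance. Indeed, its mapping torus contains a power of each $\beta$.

\begin{theo}\label{induct}
Let $G$ be convex-cocompact and $\varphi\in\Aut(G)$.
\begin{enumerate}
\item (Classes). For every $g\in G$, the sequence $\|\varphi^n(g)\|$ has PolExp growth.
\item (Distances). If $x,y$ are lines, then $\dd(x_n,y_n)$ has PolExp growth on average.
\item (Gates). If $x$ is a line and $P$ is a $\varphi$-invariant parabolic subgroup, then $\pi_P(x)$ is a line of $(P,t)$.
\end{enumerate}
\end{theo}

This implies Theorem \ref{main}. The sequence $f(n)=|\alpha^n\beta^{-n}|$ satisfies $f(n+1)\asymp f(n)$, because $\alpha^{n+1}\beta^{-n-1}=\alpha(\alpha^n\beta^{-n})\alpha^{-1}\cdot\alpha\beta^{-1}$. So it has PolExp growth by Lemma \ref{average}. For elements, use $\varphi^n(g)=[gtg^{-1}]_ng$. Similarly, it is enough to prove (Classes) on average.

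We prove Theorem \ref{induct} by induction on the rank. It is clear for cyclic groups, whose lines are recurrences on residue classes, up to bounded error.

\section{Direct products}\label{products}

The next lemma does not use the induction hypothesis.

\begin{lemm}[Coordinates]\label{coord}
Let $H$ be convex-cocompact and $\varphi\in\Aut(H)$. A power of $\varphi$ descends to each non-cyclic factor of $H$. A sequence in $H$ is a line if and only if its coordinate in each factor is a line.
\end{lemm}

Lines of a cyclic group do not depend on the automorphism, so the statement makes sense for cyclic factors too.

\begin{proof}
By (F4), the kernels of the projections to the non-cyclic factors are exactly the maximal centralizers of non-abelian normal subgroups of $H$. So $\varphi$ permutes them, and we may assume that it preserves each one.

Let $[\beta]_na_n$ be a basic line with drift group $Z$. The image of $Z$ in a non-cyclic factor $H_i$ has finite index in an abelian parabolic subgroup. The latter is the closure of this image under roots, so it is normalized by the image of $\beta$. Hence the $i$-th coordinate is a basic line. In $H_1(H;\R)$ we have $[\beta]_{n+1}=\varphi_*[\beta]_n+[\beta]_1$, so the cyclic coordinates are recurrences up to bounded error.

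Conversely, suppose that the non-cyclic coordinates of $x$ are basic lines with data $\beta_i,Z_i$, and that the cyclic ones are close to recurrences. The mapping torus of $H$ maps onto a finite-index subgroup of the fibre product over $\Z$ of the mapping tori of the non-cyclic factors. After passing to a power, some $\beta$ therefore maps to all the $\beta_i$. Put $Z_i=H_i$ for the cyclic factors. Then $Z=H\cap\prod Z_i$ is abelian, parabolic and normalized by $\beta$, and it has finite index in $\prod Z_i$. Each coordinate of $[\beta]_n^{-1}x_n$ is close to a recurrence in $Z_i\otimes\R$. So $x$ is close to a basic line with drift group $Z$.
\end{proof}

\begin{prop}\label{reducible}
If $G$ is reducible and Theorem \ref{induct} holds in smaller rank, then it holds for $G$.
\end{prop}

\begin{proof}
The factors $G_i$ have smaller rank, and distances and conjugacy lengths are comparable to sums over the factors. This gives (Classes) and (Distances), by Lemmas \ref{average} and \ref{coord}.

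An invariant parabolic subgroup $P$ has finite index in a product of parabolic subgroups $P_i\le G_i$, and $\pi_P$ is computed coordinatewise. If $G_i$ is cyclic, then $P_i$ is trivial or equal to $G_i$. Otherwise $P_i$ is invariant under the induced automorphism. In both cases the $i$-th coordinate of $\pi_P(x)$ is a line of $P_i$. The factors of $P$ are commensurable with the factors of the groups $P_i$. Applying Lemma \ref{coord} to each $P_i$, and then to $P$, shows that $\pi_P(x)$ is a line of $P$.
\end{proof}

From now until the end of Part \ref{infends}, $G$ is irreducible and not cyclic, and Theorem \ref{induct} is assumed in smaller rank.

\part{Relatively one-ended groups}\label{oneended}

\section{The coned-off graph}

\subsection{Admissible families}

\begin{defi}
A set $\cP$ of subgroups of $G$, called \emph{members}, is \emph{admissible} if:
\begin{itemize}
\item it is a finite union of $\varphi$-invariant conjugacy classes and contains the trivial group;
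\item it is closed under intersections, and under normalizers of nontrivial members;
\item each member is a proper parabolic subgroup, or a maximal cyclic subgroup meeting all other members trivially;
\item every subgroup which is virtually a direct product of two infinite groups lies in a member.
\end{itemize}
The pair $(G,\cP)$ is \emph{good} if the conclusions of Theorem \ref{induct} hold for the automorphisms given by all elements of $E$ of positive degree, when drift groups and the subgroup $P$ are required to be members.
\end{defi}

A non-cyclic centralizer of a nontrivial element is reducible by (F4), so it lies in a member. Hence members of the second kind are centralizers, and all members are convex-cocompact. They satisfy Theorem \ref{induct}, being cyclic or of smaller rank. A member properly contained in another one has smaller rank.

\begin{lemm}\label{canonical}
After passing to a power, the proper parabolic subgroups whose conjugacy class is $\varphi$-periodic form an admissible family $\cP$. If $(G,\cP)$ is good, then Theorem \ref{induct} holds for $\varphi$.
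\end{lemm}

\begin{proof}
By (F2), we may assume that all these conjugacy classes are fixed. An intersection or normalizer of members has only parabolic iterates, so its class is periodic. Normalizers of nontrivial members are proper by (F4).

Let $K$ be virtually a product of two infinite groups. Its support is a join by (F4). By (F3), the smallest parabolic subgroup containing $K$ is again virtually such a product. So $K$ lies in a maximal subgroup of this kind, and these maximal subgroups are proper and parabolic. They are permuted by $\varphi$, hence they are members.

Finally, all drift groups and all proper invariant parabolic subgroups are members.
\end{proof}

Fix an admissible family $\cP$ and a $G$-cocompact convex set $X$. For a representative $P$ of each conjugacy class in $\cP$, choose a $P$-cocompact convex set $X_P$. We enlarge $X$ so that it contains these sets. A \emph{piece} is a translate $C=gX_P$, indexed by the coset $gP$, and its \emph{group} is $G_C=gPg^{-1}$. We also choose, $G$-equivariantly, a piece $Y_P$ with group $N_G(P)$ for each nontrivial member $P$. Every piece with group $P$ lies in a uniform neighbourhood of $Y_P$.

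\begin{lemm}\label{inter}
For any two pieces, the set $\pi_C(C')$ has boundedly many orbits under $G_C\cap G_{C'}$. It is at uniformly bounded Hausdorff distance from a piece with this group. The members contained in a given member $P$ form finitely many $P$-conjugacy classes.
\end{lemm}

\begin{proof}
Let $x,x'\in\pi_C(C')$ have gates $y,y'$ in $C'$. By (\ref{rect}), $x'x^{-1}=y'y^{-1}$. If $x,x'$ lie in one $G_C$-orbit and $y,y'$ lie in one $G_{C'}$-orbit, this element belongs to $G_C\cap G_{C'}$. This bounds the number of orbits.

Up to translation by $G$, the group $G_C\cap G_{C'}$ is therefore generated by elements of bounded length, and $\pi_C(C')$ is close to a fixed orbit of it. This leaves finitely many possibilities and gives the second assertion. For the third, take $G_{C'}\le G_C=P$. Then some piece with group $G_{C'}$ is close to $C$, and there are finitely many such pieces modulo $P$.
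\end{proof}

The bound on the number of orbits holds for any finite collection of conjugacy classes of convex-cocompact subgroups, with the same proof.

\subsection{Hyperbolicity}

Let $(\hat X,\hd)$ be the graph obtained from $X$ by joining any two points that lie in a common piece.

\begin{lemm}\label{hyp}
The graph $\hat X$ is hyperbolic. The interval $I(x,y)$, and every geodesic of $X$ from $x$ to $y$, are at uniformly bounded Hausdorff distance from a geodesic of $\hat X$. Moreover, there are constants $L,c$ such that, for every convex $Y\subset X$:
\begin{enumerate}
\item if $\cH(z,z')\subset\cW(Y)$ and $\dd(z,z')\geq L$, then $\hd(z,Y)\le c$;
\item if $\hd(I(x,y),Y)>c$, then fewer than $L$ hyperplanes of $\cH(x,y)$ cross $Y$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $L=|X/G|$. Suppose that $o,ou,ow\in X$, where $u\in A_\Delta$ and $w\in A_{\Delta'}$ have length at least $L$ and $\Delta'\subset\Delta^\perp$. The group $G\cap o(A_\Delta\times A_{\Delta'})o^{-1}$ acts cocompactly on $X\cap o(A_\Delta\times A_{\Delta'})$. By the pigeonhole principle it meets both direct factors nontrivially, so it lies in a member. There are finitely many triples $(o,\Delta,\Delta')$ modulo $G$. Hence $o,ou,ow$ are at uniformly bounded $\hd$-distance from each other. With (\ref{rect}) this gives (1). For (2), apply (1) to the gates in $I(x,y)$ of $\pi_Yx$ and $\pi_Yy$.

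Let $p\in I(x,y)$ and let $\gamma$ be a geodesic of $X$ from $x$ to $y$. Take $q\in\gamma$ with $\dd(x,q)=\dd(x,p)$, and let $o$ be the median of $x,p,q$. The sets $\cH(o,p)$ and $\cH(o,q)$ have the same size and cross each other. So $\hd(p,q)$ is bounded, by the previous paragraph. Choosing $\gamma$ through the median of $x,y,z$, we see that $I(x,y)$ lies in a bounded $\hd$-neighbourhood of $I(x,z)\cup I(z,y)$. Also, $I(x,y)$ has $\hd$-diameter at most $1$ if $\hd(x,y)\le1$. By Bowditch's criterion \cite[Proposition 3.1]{Bow}, these two properties imply that $\hat X$ is hyperbolic and that intervals are close to geodesics.
\end{proof}

\begin{lemm}\label{acyl}
\begin{enumerate}
\item If $1\neq g\in G_C$, then $\hd(x,C)\le\hd(x,gx)+O(1)$, uniformly in $g,C,x$.
\item An element of $G$ lying in no member has cyclic centralizer and is loxodromic on $\hat X$.
\item There is $\epsilon>0$ such that, if $\hd(x,y)\geq1/\epsilon$, any two elements of $G$ moving both $x$ and $y$ by at most $\epsilon\,\hd(x,y)$ in $\hat X$ commute.
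\item The stabilizer in $G$ of a point of $\partial\hat X$ is cyclic and meets every member trivially.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Cyclically reducing $x^{-1}gx$ gives a point $x'\in I(x,gx)$ on a combinatorial axis of $g$. Every hyperplane crossing this axis crosses the $g$-invariant set $C$. So $\hd(x',C)\le c$ by Lemma \ref{hyp}(1).

(2) The centralizer of such an element $g$ is cyclic and convex-cocompact. It meets members trivially, because they are closed under roots. By Lemma \ref{inter}, each piece is crossed by boundedly many hyperplanes of an axis of $g$. Hence $\hd(x,g^mx)$ grows linearly.

(3) Let $N$ be the size of a ball of radius $14L$ in $A$. Let $g,h$ be the two elements, and let $p\in I(x,y)$ be halfway between $x$ and $y$ for $\hd$. Below, $k$ and $k'$ are words of length at most $2N+4$ in $g,h$. If $\epsilon$ is small, then $I(p,kp)$ is far from $I(x,k'x)$ and $I(y,k'y)$. So it shares fewer than $L$ hyperplanes with each of them.

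Let $\ell(u,v)\in\Z^\Gamma$ count the hyperplanes of $\cH(u,v)$ by label, and set $\tau(k)=\ell(x,kp)-\ell(x,p)$. Then
\[\tau(kk')-\tau(k)=\ell(k^{-1}x,k'p)-\ell(k^{-1}x,p).\]
This differs from $\tau(k')$ only through hyperplanes in $\cH(x,k^{-1}x)\cap\cH(p,k'p)$, hence by at most $2L$ in the $\ell^1$-norm. So $|\tau(k)|\le10L$ for each commutator $k=gh^jg^{-1}h^{-j}$ with $0\le j\le N$.

A hyperplane of $\cH(p,kp)$ which is not in $\cH(x,y)$ separates $x$ from $kx$, or $y$ from $ky$. There are at most $2L$ of these. Hyperplanes of $\cH(x,y)$ with a given label are nested, so those separating $p$ from $kp$ all contribute to $\tau(k)$ with the same sign. Thus $\dd(p,kp)\le14L$. Two of the $N+1$ commutators must then coincide. So $g$ commutes with a nonzero power of $h$, and hence with $h$.

(4) An element fixing a boundary point has bounded displacement along a quasigeodesic ray to that point. The stabilizer is therefore abelian by (3), and it meets members trivially by (1). Non-cyclic abelian subgroups lie in members.
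\end{proof}

\section{Twins}

An \emph{object} is either a nontrivial member, or a point of $E/\langle\beta\rangle$ for some $\beta$ of positive degree. The group $E$ acts on objects. Two objects are \emph{twins} if some element of positive degree fixes both; equivalently, the $G$-orbit of the pair is periodic under $t$. The name is taken from \cite{DL}. Objects are \emph{linked} if they are joined by a finite sequence of twins. This equivalence relation is $E$-invariant.

Nested nontrivial members are twins, by the last assertion of Lemma \ref{inter}. So members with nontrivial intersection are linked. The goal of this section is the following result.

\begin{theo}\label{twins}
Let $\alpha,\beta\in E$ have degree $1$. If $\hd([\alpha]_n,[\beta]_n)$ is bounded, then the objects $\langle\alpha\rangle\in E/\langle\alpha\rangle$ and $\langle\beta\rangle\in E/\langle\beta\rangle$ are linked.
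\end{theo}

\subsection{Covers and chains}

Fix a non-principal ultrafilter $\omega$ on $\N$. In this subsection, points, pieces and members are sequences modulo $\omega$. All statements, including boundedness, are meant $\omega$-almost surely. We identify points of $X$ with nearby elements of $G$.

Let $\hd(x,y)$ be bounded. A \emph{chain} from $x$ to $y$ consists of points $x=z_0,\dots,z_m=y$ and pieces $C_1,\dots,C_m$, with $z_{i-1}$ and $z_i$ at bounded $\dd$-distance from $C_i$. Its \emph{groups} are the $G_{C_i}$. A \emph{cover} of $(x,y)$ is a finite set $\cR$ of members such that all but boundedly many hyperplanes of $\cH(x,y)$ cross a piece chosen for one of them.

By Lemma \ref{inter}, the choice of pieces does not matter, and enlarging the members of a cover gives a cover. The same lemma shows that, if $\cR$ and $\cR'$ are covers, then so is $\{M\cap M'\mid M\in\cR,\ M'\in\cR'\}$. The groups of a chain form a cover, so covers exist.

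\begin{lemm}\label{chain}
If $\cR$ is a cover of $(x,y)$, there is a chain from $x$ to $y$ each of whose groups is trivial or contained in an element of $\cR$.
\end{lemm}

\begin{proof}
We argue by induction on the largest rank in $\cR$. The case of rank $0$ is clear. Choose a piece for each element of $\cR$. For such a piece $C$ and $h\in\cH(x,y)$, put $e_C(h)=0$, $1$ or $2$ according to whether $C$ lies on the side of $y$, crosses $h$, or lies on the side of $x$. Each function $e_C$ is monotone for the partial order of $\cH(x,y)$ by separation from $x$. So some geodesic from $x$ to $y$ crosses the hyperplanes in the lexicographic order of $(e_C)_C$. It splits into at most $3^{|\cR|}$ segments $[z,z']$, each of which is bounded or satisfies $\cH(z,z')\subset\cW(C)$ for one of our pieces.

Consider a segment of the second kind, with the notation of (\ref{rect}). Let $\Delta$ be the common link of the letters of $u$. The group $G\cap pA_\Delta p^{-1}$ has at most $|X/G|$ orbits on the convex set $X\cap pA_\Delta$, which contains $z$. So it has an element $g$ with $\dd(gp,z)\le|X/G|$. We have $\dd(gp',z')=\dd(gp,z)$ and $\cH(gp,gp')=\cH(z,z')$.

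If $G_{gC}=G_C$, the single piece $gC$ gives a chain from $z$ to $z'$. Otherwise $G_C\cap G_{gC}$ has smaller rank and covers $(z,z')$, and we use the induction hypothesis.
\end{proof}

The \emph{complexity} of a cover is the list of the numbers of its members of each rank. Complexities are compared lexicographically, starting from the highest rank.

\begin{lemm}[Least cover]\label{least}
There is a unique cover $\cR(x,y)$ of minimal complexity. None of its members contains another one, and each of them is contained in a member of any other cover. Moreover $\cR(\psi x,\psi y)=\psi\cR(x,y)$ for every automorphism $\psi$ induced by an element of $E$.
\end{lemm}

\begin{proof}
Let $\cR$ have minimal complexity. Clearly none of its members contains another one. If $M\in\cR$ were contained in no member of a cover $\cR'$, replacing $M$ by the groups $M\cap M'$, for $M'\in\cR'$, would lower the complexity. Uniqueness follows.

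The automorphism $\psi$ is a quasi-isometry of $G$ which preserves $\cP$, so it takes chains to chains. By Lemma \ref{chain} it takes covers to covers. It also preserves complexity.
\end{proof}

\subsection{Proof of Theorem \ref{twins}}

We take $\omega$ to be an idempotent ultrafilter. Thus, for every $J\in\omega$, there is $k\geq1$ such that $J$ also belongs to the translate $\omega+k$. Let $x=[\alpha]$ and $y=[\beta]$. Consider the finite set of sequences of objects formed by the members of $\cR(x,y)$ and by $x_n\langle\alpha\rangle=t^n\langle\alpha\rangle$ and $y_n\langle\beta\rangle=t^n\langle\beta\rangle$.

Let $z$ be a sequence in $G$. For $M\in\cR(x,y)$, let $M^z$ be the largest constant member $P$ such that $zPz^{-1}\le M$. It exists because $\cP$ is closed under intersections and ranks are bounded. Say that $M$ is \emph{visible at $z$} if $M^z\neq1$. Say that $O=x\langle\alpha\rangle$ is visible at $z$ if $z^{-1}x$ is constant, and then put $O^z=z^{-1}O$. The same definition applies to $y\langle\beta\rangle$.

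A \emph{bad pair} is an ordered pair $(O,O')$ of objects from our finite set which are not linked and are both visible at some $z$. In a chain given by Lemma \ref{chain}, the objects corresponding to consecutive nontrivial pieces, or to an endpoint and the adjacent such piece, are visible at a common point. So if there is no bad pair, then $t^n\langle\alpha\rangle$ and $t^n\langle\beta\rangle$ are linked for some $n$, and the theorem follows. We now show that there is no bad pair.

\paragraph{The type of a bad pair.}
We claim that $z$ is unique up to bounded distance. This is clear if one of the objects comes from $x$ or $y$. Suppose that two members $M,M'$ are both visible at $z_1$ and at $z_2$, and let $P_i=z_iM^{z_i}z_i^{-1}$. The piece $Y_{P_i}$ is close to $z_i$. It is also close to any given piece with group $M$, by Lemma \ref{inter}. So $N_G(P_1)$, $M$ and $N_G(P_2)$ are the nontrivial groups of a chain from $z_1$ to $z_2$, and all three are linked to $M$. Similarly, $(z_1,z_2)$ has a cover by members linked to $M'$. Members of these two covers intersect trivially. Hence $\dd(z_1,z_2)$ is bounded, as claimed.

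The $G$-orbit of the constant pair $(O^z,O'^z)$ is thus well defined. We call it the \emph{type} of the bad pair. Let $\mathcal T(\omega)$ be the finite multiset of types.

\paragraph{Recurrence.}
Up to bounded error, $x_{n+k}$ and $y_{n+k}$ are the images of $x_n$ and $y_n$ under $\varphi^k$. By Lemma \ref{least}, the least covers for $\omega$ and $\omega+k$ have the same complexity, and
\begin{equation}\label{shift}
\mathcal T(\omega+k)=t^k\,\mathcal T(\omega).
\end{equation}

Choose sequences representing the members of $\cR(x,y)$, and a sequence $z$ for each bad pair. There is $J\in\omega$ on which the following finitely many conditions hold, with fixed constants. The chosen members are distinct, have constant ranks and form a cover. The objects of each bad pair are not linked. The inclusions $zM^zz^{-1}\le M$ hold, and the relevant elements $z^{-1}x$ and $z^{-1}y$ are constant.

Take $k\geq1$ with $J\in\omega+k$. The same sequences form a cover for $\omega+k$. It has minimal complexity, so it is the least cover. Each bad pair for $\omega$ is a bad pair for $\omega+k$, and the subgroups in its new type contain those in its old type. By (\ref{shift}), the number of bad pairs and the sum of the ranks of these subgroups are the same for both ultrafilters. Therefore $\mathcal T(\omega+k)=\mathcal T(\omega)$.

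By (\ref{shift}) again, every type is periodic under $t$. So $O^z$ and $O'^z$ are twins. Translating by $z$, and using that nested members are twins, we find that $O$ and $O'$ are linked. This is a contradiction. \qed

\subsection{The network}\label{network}

Suppose now that $\cP$ has nontrivial members and that they are all linked. The stabilizer of a point of $E/\langle\beta\rangle$ is cyclic, so such points can be deleted from the interior of a sequence of twins. Since $G$ is finitely generated, finitely many $E$-orbits of pairs of twins form the edge set of a connected graph $\cN$ whose vertices are the nontrivial members.

The group $E$ acts on $\cN$ by isometries. The action of $G$ is cocompact, with vertex stabilizers $N_G(P)\in\cP$. Hence $P\mapsto Y_P$ defines a $G$-equivariant quasi-isometry from $\cN$ to $\hat X$ \cite[Theorem 5.1]{CC}.

\begin{lemm}\label{nopar}
Every $\beta\in E$ of positive degree is loxodromic on $\cN$ or has a power fixing a vertex.
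\end{lemm}

\begin{proof}
Suppose that $\beta$ has bounded orbits. After passing to a power, Theorem \ref{twins} applies to $\beta$ and to an element fixing a vertex. So $\langle\beta\rangle$ is linked to a member, and a power of $\beta$ fixes a vertex.

It remains to exclude that $\beta$ is parabolic, with fixed point $\xi$. Let $\psi$ be conjugation by $\beta$. Let $q_i$ tend to $\xi$ along a quasigeodesic ray of $\hat X$. Choose $p_i$ on a geodesic of $X$ from a base point to $q_i$, with $\hd$-distance to both ends tending to infinity. Let $y_i^{\pm\ell}$ be points of this geodesic at $\hd$-distance $\ell$ after and before $p_i$. We work modulo an ultrafilter on the index $i$.

Least covers are local in the following sense: if $M\in\cR(y,y')$, $\hd(y,z)$ is bounded, and $I(y,z)$ is farther from $Y_M$ than a suitable constant, then $M\in\cR(z,y')$. Indeed, the members of $\cR(y,z)$ are close to $I(y,z)$ by Lemma \ref{hyp}(2), so none of them contains $M$. Lemma \ref{least} then gives $M\le M'\le M''$, with $M'\in\cR(z,y')$ and $M''\in\cR(y,y')$. Hence $M=M'$.

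Let $\cR$ be the set of members lying in $\cR(y^{-\ell},y^\ell)$ for all large $\ell$. By locality, only finitely many of them are within any given distance of $p$. Also by locality, $\cR$ is $\psi$-invariant, since $\psi$ moves the points $y^{\pm\ell}$ a $\hd$-distance bounded independently of $\ell$. Since $\beta$ is parabolic, each $\beta^j$ moves the vertices of $\cN$ near $p$ a distance bounded independently of $j$. So every element of $\cR$ has a finite orbit. No power of $\beta$ fixes a vertex, so $\cR$ is empty.

For fixed $\ell$ and large $\ell'$, the members of $\cR(y^{-\ell'},y^{\ell'})$ are therefore far from $I(y^{-\ell},y^\ell)$. By Lemma \ref{hyp}(2), $\dd(y^{-\ell},y^\ell)$ is bounded. Fix a large $\ell$. The triple $y^{-\ell},p,y^\ell$ and its image under $\psi$ have bounded $\dd$-diameter. So all but boundedly many hyperplanes of $\cH(p,\psi p)$ cross both $I(y^{-\ell},\psi y^{-\ell})$ and $I(y^\ell,\psi y^\ell)$. These two intervals are far apart in $\hat X$, so $\dd(p,\psi p)$ is bounded.

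Thus $p_i^{-1}\psi(p_i)$ takes the same value at two distinct points $p_i,p_j$, and $h=p_ip_j^{-1}\neq1$ commutes with $\beta$. Then $h$ fixes $\xi$, so it is loxodromic by Lemma \ref{acyl}. The parabolic isometry $\beta$ would preserve the two endpoints of $h$, which is impossible.
\end{proof}

\section{A combination theorem}

\subsection{Summing local distances}

The following lemma abstracts the argument of \cite[\S6.4]{CHHL}. We will apply it twice.

Let $G$ act geometrically on a space $Y$, and let $E$ act on a connected hyperbolic graph $\cN$, with $G$ acting cocompactly. Suppose that each vertex $u$ comes with a nonempty subset $Y_u\subset Y$ and a symmetric function $\dd_u:Y\times Y\to\R_+$, both depending $G$-equivariantly on $u$. Suppose also that each nontrivial drift group $Z\in\cP$ is assigned a vertex $v_Z$ fixed by its normalizer in $E$.

A basic line $[\beta]_na_n$ is \emph{anchored} at $v$ if $\beta$ fixes $v$, and either $Z=1$ or $v=v_Z$. We then view it as the sequence $[\beta]_na_no\in Y_{t^nv}$, for some $o\in Y_v$.

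\begin{lemm}\label{sum}
Assume the following.
\begin{itemize}
\item[(S1)] Stabilizers in $G$ of points of $\partial\cN$ are cyclic. Each element of positive degree is loxodromic or has a power fixing a vertex.
\item[(S2)] If $\sigma$ is a quasigeodesic edge path from $v$ to $w$, and $x\in Y_v$, $y\in Y_w$, then
\[\dd(x,y)\asymp|\sigma|+\sum_{u\in\sigma}\dd_u(x,y),\]
with constants depending only on those of $\sigma$.
\item[(S3)] There is $c$ such that $|\dd_u(x,y)-\dd_u(x',y)|\le c$ whenever $x\in Y_v$, $x'\in Y_{v'}$, and $u$ is at distance more than $c$ from a geodesic $[v,v']$.
\item[(S4)] For anchored lines $x,y$ and any vertex $u$, the sequence $\dd_{t^nu}(x_n,y_n)$ has PolExp growth on average. This holds for every element of positive degree in the role of $t$.
\end{itemize}
Then (Distances) holds for lines with drift groups in $\cP$, and (Classes) holds for elements which are loxodromic on $\cN$.
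\end{lemm}

\begin{proof}
After passing to a power, $t$ acts trivially on $\cN/G$, so every vertex anchors a flow line. We may also assume that each of the two lines $x,y$ is anchored or is the flow line of a loxodromic element.

Let $\alpha,\beta$ be the corresponding elements of $E$. Let $v,w$ be the anchors, chosen arbitrarily in the loxodromic case. Then $x_n\in Y_{t^n\alpha^{-n}v}$ and $y_n\in Y_{t^n\beta^{-n}w}$. If $\beta$ is loxodromic, (S3) shows that replacing $y$ by a flow line anchored at $\beta^{-r}w$, with $r$ large, changes $\dd_{t^nu}(x_n,y_n)$ by a bounded amount. So the conclusion of (S4) also holds for loxodromic flow lines.

Suppose that $\alpha$ and $\beta$ are loxodromic with the same repelling point. The stabilizer of this point in $E$ is cyclic-by-cyclic, so $\alpha^2$ and $\beta^2$ commute. Then $\alpha^{2n}\beta^{-2n}$ is the $n$-th power of an element of $G$, and its length is zero or grows linearly.

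In all other cases, join $\alpha^{-n}v$ to $\beta^{-n}w$ by the path $\sigma_n$ formed by the segments $\alpha^{-j}[\alpha^{-1}v,v]$, the segment $[v,w]$, and the segments $\beta^{-j}[w,\beta^{-1}w]$, for $0\le j<n$. These paths are uniform quasigeodesics, and we apply (S2) to $t^n\sigma_n$. If both lines are anchored, $\sigma_n$ is constant and we are done.

Otherwise $|\sigma_n|\asymp n$. Fix a large $r$. The vertices of $[v,w]$ and of the segments with $j<r$ contribute a fixed number of terms, each of which has PolExp growth on average. Now suppose that $\beta$ is loxodromic, and consider a vertex $\beta^{-j}u$, with $u\in[w,\beta^{-1}w]$ and $r\le j<n$. Put $l=n-j$. Translating by $\beta^nt^{-n}\in G$ and using (S3), we see that its contribution is
\[\dd_{\beta^lu}(z_l,o)+O(1).\]
Here $z$ is a fixed flow line of $(G,\beta)$ anchored at $\beta^rw$, and $o\in Y_w$ is a fixed point. The constant sequence $o$ is the flow line of the loxodromic element $\beta$ in $(G,\beta)$. So the displayed term has PolExp growth on average in $l$. The same applies to $\alpha$, and Lemma \ref{average} gives (Distances).

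Finally, let $g\in G$ be loxodromic. Put $g_n=\varphi^n(g)$, and let $x$ be a flow line anchored at a vertex $v$. Apply (S2) to the image under $t^n$ of the path $\bigcup_{0\le j<m}g^j[v,gv]$. Divide by $m$ and let $m\to\infty$. By (S3), for a fixed large $r$,
\[\|g_n\|\asymp\sum_{u\in[v,gv]}\dd_{t^nu}(g_n^{-r}x_n,\,g_n^rx_n).\]
The sequences $g_n^{\pm r}x_n$ are flow lines anchored at $g^{\pm r}v$, so (S4) applies.
\end{proof}

\subsection{Gates along the network}

We return to the setting of Section \ref{network}. We take $Y=X$, the pieces $Y_u$ chosen earlier, $v_Z=Z$, and $\dd_u(x,y)=|\cH(x,y)\cap\cW(Y_u)|$.

\begin{prop}\label{gates}
Suppose that the nontrivial members are all linked. Let $P$ be a nontrivial member normalized by $t$, and let $y$ be a line with drift groups in $\cP$. Then $\pi_P(y)$ is a line of $P$.
\end{prop}

\begin{proof}
By Lemma \ref{nopar}, we may assume that $y$ is anchored or is the flow line of a loxodromic element $\beta$. In the second case, Lemma \ref{hyp}(2) shows that $\pi_P(y)\approx\pi_P(z)$ for a flow line $z$ anchored at $\beta^{-r}w$, with $r$ large. So we may assume that $y$ is anchored, say at $w$.

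Join $P$ to $w$ by a path in $\cN$. After passing to a power, each edge of this path is fixed by an element of degree $1$. We get a finite sequence of lines, starting with the constant line $[t]$ and ending with $y$, in which consecutive lines are anchored at a common vertex $v$. Two such lines have the form
\[y'_n=[\gamma]_nu'_n,\qquad y''_n=[\gamma]_nu''_n,\]
where $\gamma$ normalizes the member $P'=N_G(v)$ and $u',u''$ are lines of $(P',\gamma)$. It suffices to show that, if $w'=\pi_P(y')$ is a line of $P$, then so is $w''=\pi_P(y'')$.

Let $Q=P\cap P'$. Then $P\cap[\gamma]_nP'[\gamma]_n^{-1}=\varphi^n(Q)$. If $Q=1$, Lemma \ref{inter} gives $w''\approx w'$. If $Q\ne1$ and one of $P,P'$ is not parabolic, then $P=P'=N_G(P)$, and $y''$ is already a line of $P$. So assume that $P,P',Q$ are nontrivial and parabolic.

By the last assertion of Lemma \ref{inter}, we may pass to a power, change $t$ within $Pt$, and change $\gamma$ within $P'\gamma$, so that both $t$ and $\gamma$ normalize $Q$. Let $N=N_G(Q)$ and $N_P=N\cap P$. After conjugating in $A$, we have $Q=G\cap A_\Delta$ and $N\le A_\Delta\times A_{\Delta^\perp}$, where $\Delta$ is the support of $Q$. We may take $\pi_Q$ to be the gate to $A_\Delta$.

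By Lemma \ref{inter}, $w'_n$ and $w''_n$ are uniformly close to a common coset of $Q$ in $N_P$. So we may assume that they lie in $N_P$ and have the same $A_{\Delta^\perp}$-coordinate. Property (Gates) for $P$ shows that $w'\approx\pi_{N_P}(w')$ is a line of $N_P$. By Lemma \ref{coord}, the coordinates of $w''$ in the factors of $N_P$ contained in $A_{\Delta^\perp}$ are therefore lines.

The $A_\Delta$-coordinate of $w''_n$ is $\pi_Q(w''_n)\approx\pi_Q(y''_n)$. Since $[\gamma]_n\in A_\Delta\times A_{\Delta^\perp}$, this is the $A_\Delta$-coordinate of $[\gamma]_n\pi_Q(u''_n)$. Property (Gates) for $P'$ shows that $\pi_Q(u'')$ is a line of $(Q,\gamma)$. So $[\gamma]_n\pi_Q(u''_n)$ is a line of $(N,t)$, and its coordinates are lines by Lemma \ref{coord}.

The factors of $N$ and of $N_P$ contained in $A_\Delta$ are commensurable with those of $Q$, compatibly with $t$. Hence all coordinates of $w''$ are lines. By Lemma \ref{coord}, $w''$ is a line of $N_P$, and therefore of $P$.
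\end{proof}

\begin{theo}\label{comb}
Let $\cP$ be admissible. If it has nontrivial members and they are all linked, then $(G,\cP)$ is good.
\end{theo}

\begin{proof}
Property (Gates) is Proposition \ref{gates}. We check the hypotheses of Lemma \ref{sum}. Condition (S1) follows from Lemmas \ref{acyl}(4) and \ref{nopar}, and (S3) from Lemma \ref{hyp}(2). For (S4), change $t$ so that it fixes $u$, and apply Proposition \ref{gates} and (Distances) to the member $N_G(u)$.

For (S2), note that the pieces of adjacent vertices are at bounded distance. So $x$ is joined to $y$ by a path consisting of paths in the pieces $Y_u$, for $u\in\sigma$, and of $O(|\sigma|)$ other edges. This path crosses every hyperplane of $\cH(x,y)$, which gives the upper bound on $\dd(x,y)$.

For the lower bound, $|\sigma|\asymp\hd(x,y)\le\dd(x,y)$. Fix a geodesic $\gamma$ of $X$ from $x$ to $y$, and a large constant $c_1$. Let $\gamma_u$ be the shortest subsegment containing all points of $\gamma$ within $\hd$-distance $c_1$ of $Y_u$. By Lemma \ref{hyp}, $\dd_u(x,y)\le|\gamma_u|+2L$, and $\gamma_u$ has bounded $\hd$-diameter. Since $\sigma$ is a quasigeodesic, each edge of $\gamma$ lies in boundedly many of the segments $\gamma_u$. This proves (S2).

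Lemma \ref{sum} now gives (Distances), and (Classes) for loxodromic elements. Any other element lies in a member by Lemma \ref{acyl}(2), and (Classes) holds there.
\end{proof}

\section{The JSJ decomposition}

\begin{theo}\label{one}
Let $\cP$ be an admissible family of parabolic subgroups. If $G$ has no free splitting relative to $\cP$, then $(G,\cP)$ is good.
\end{theo}

If $\cP=\{1\}$, then $X=\hat X$ and $G$ is a one-ended hyperbolic group. All basic lines to be considered are flow lines, and the result is contained in \cite[Theorems 1.2 and 1.7]{CHHL}. So we assume that $\cP\neq\{1\}$.

\subsection{An invariant tree}

By \cite[Theorems 2.20 and 6.5]{GL1}, $G$ has a JSJ tree over cyclic subgroups relative to $\cP$. Its non-rigid vertex groups are fundamental groups of compact surfaces; non-cyclic abelian groups do not occur, because they lie in members. The boundary subgroups of such a surface are the maximal cyclic subgroups that meet an incident edge group or a member nontrivially. A rigid vertex group has no splitting over a cyclic or trivial group relative to its incident edge groups and the members that it contains.

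The centralizer of an edge group is cyclic or lies in a member, so it is elliptic. Therefore the collapsed tree of cylinders for commensurability \cite{GL2} is again a JSJ tree. It is $\varphi$-invariant, and the edges at a surface vertex carry distinct maximal boundary subgroups.

As in \cite[\S3]{CHHL}, we pass to a power and refine this tree along the Nielsen--Thurston reduction curves. We get a tree $T$ with an action of $E$ and infinite cyclic edge groups, in which all members are elliptic. Each vertex is of one of three kinds:
\begin{itemize}
\item a rigid vertex;
\item a vertex on whose group some representative of the outer class of $\varphi$ acts as the identity;
\item a surface vertex on which $\varphi$ is a pseudo-Anosov homeomorphism equal to the identity on the boundary.
\end{itemize}

At each pseudo-Anosov vertex, add a terminal edge for every boundary subgroup that does not carry an edge yet. Subdivide the edges joining two pseudo-Anosov vertices. Then collapse all edges that contain no pseudo-Anosov vertex. The result is a bipartite $E$-tree $T'$, with pseudo-Anosov vertices $V_0$ and other vertices $V_1$.

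The group $G$ is hyperbolic relative to the stabilizers of the vertices in $V_1$ \cite[Theorem 0.1]{Dah}. These stabilizers form a malnormal family, and they are convex-cocompact \cite[Theorem 1.1]{SW}. Each nontrivial member lies in exactly one of them.

\subsection{Rigid vertices}

\begin{lemm}\label{rigid}
Let $R$ be the stabilizer of a vertex in $V_1$. The conclusions of Theorem \ref{induct} hold in $R$ for the automorphisms induced by $E$, when drift groups and the subgroup $P$ are members of $\cP$.
\end{lemm}

\begin{proof}
We may assume that $R$ is not cyclic and has the same rank as $G$, so that it is irreducible. We also assume that $t$ normalizes $R$. Let $\cP_R$ consist of the members contained in $R$, together with the centralizers of those edge groups of $T$ which lie in $R$ and in no member. After passing to a power, this is an admissible family for $R$, and it has a nontrivial member. In the rest of the proof, members and $\hat X$ refer to $(R,\cP_R)$. By Theorem \ref{comb}, it suffices to show that all nontrivial members are linked.

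Consider the subtree of $T$ collapsed to the vertex of $R$. Each of its edge groups lies in a member, and each nontrivial member meets one of its vertex groups nontrivially. So it is enough to link any two members $P,P'$ that meet the same vertex group $V$ nontrivially.

Let $S$ be a finite generating set of $V$. We claim that
\[\mu_n=\inf_{o\in\hat X}\max_{s\in S}\hd(o,\varphi^n(s)o)\]
is bounded. This is clear if $V$ is cyclic or of the second kind. Suppose that $V$ is rigid and not cyclic, and that $\mu_n$ is unbounded. Rescaling $\hat X$ by $\mu_n$ and passing to a limit gives a minimal action of $V$ on an $\R$-tree without a global fixed point.

Finitely generated subgroups of members are elliptic in this tree. By Lemma \ref{acyl}(1), a nontrivial element of a member fixes no arc. By Lemma \ref{acyl}(3), arc stabilizers are abelian, and they are therefore cyclic. Ascending chains of cyclic subgroups of $A$ stabilize, so the action is stable. The tree is not a line, for otherwise $V$ would be virtually solvable, hence abelian, hence contained in a member.

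The group $V$ is finitely presented. By the relative form of the Rips--Bestvina--Feighn theorem \cite[Theorems 9.5 and 9.6]{BF}, it splits relative to its incident edge groups and the members that it contains. The edge group $K$ of this splitting has a normal subgroup $K_0$ which fixes an arc, with $K/K_0$ virtually cyclic. If $K_0\neq1$, its normalizer is cyclic by Lemma \ref{acyl}(2). So $K$ is cyclic or trivial in all cases. This contradicts rigidity and proves the claim.

Apply Lemma \ref{acyl}(1) to the images under $\varphi^n$ of fixed nontrivial elements of $P\cap V$ and $P'\cap V$. It shows that $\hd(Y_{\varphi^nP},Y_{\varphi^nP'})$ is bounded. Let $\alpha,\beta$ be elements of degree $1$ normalizing $P,P'$ respectively. Their flow lines stay close to these two pieces, so $\hd([\alpha]_n,[\beta]_n)$ is bounded. By Theorem \ref{twins}, $P$ and $P'$ are linked.
\end{proof}

\subsection{Pseudo-Anosov vertices}

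\begin{proof}[Proof of Theorem \ref{one}]
If $V_0$ is empty, this is Lemma \ref{rigid}. Otherwise we apply Lemma \ref{sum} to $\cN=T'$, with $v_Z$ the vertex of $V_1$ fixed by $Z$. Let $Y$ be the associated tree of spaces. For $r\in V_1$, the space $Y_r$ is a Cayley graph of $G_r$. For $u\in V_0$, the space $Y_u$ is the universal cover of the surface, and we identify the edges at $u$ with the boundary lines of $Y_u$.

For $u\in V_0$, let $\rho_u(x)$ be $x$ itself if $x\in Y_u$, and otherwise the boundary line beyond which $x$ lies. Put $\dd_u(x,y)=\dd(\rho_u(x),\rho_u(y))$, measured in $Y_u$.

For $r\in V_1$, let $\rho_r(x)$ be $x$ itself if $x\in Y_r$. Otherwise let $e=ru$ be the first edge in the direction of $x$, and let $\rho_r(x)$ be the projection of $\rho_u(x)$ to the line $e$, regarded as a point of $Y_r$. Put $\dd_r(x,y)=\dd(\rho_r(x),\rho_r(y))$.

Projections to peripheral subgroups are coarsely independent of the metric \cite{Sis}, so $\rho_r\approx\pi_{G_r}$. Conditions (S1) and (S3) are immediate, since distinct boundary lines have bounded projections to each other. Condition (S2) follows from the distance formula for relatively hyperbolic groups \cite[Theorem 3.1]{Sis}, applied to $G$ and to the surface groups relative to their boundary subgroups. Here we use that cyclic subgroups of $G$ are undistorted. In particular, the surface groups are undistorted in $G$.

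For (S4) we use two facts from \cite[\S5.1.4]{CHHL} about the action of the stabilizer $E_u$ on $Y_u$.
\begin{itemize}
\item[(a)] Projections to boundary lines commute with $E_u$, up to a uniformly bounded error.
\item[(b)] If no power of $\beta\in E_u$ preserves a boundary line $e$, then every orbit of $\beta$ has bounded projection to $e$.
\end{itemize}

Let $e=ru$ be an edge, and choose $t$ so that it fixes the line $e$ pointwise. Let $x$ be a line anchored at a vertex on the same side of $e$ as $u$. Then $\rho_u(x_n)$ is either a boundary line $t^ne'$ with $e'\neq e$, or a point $t^n\beta^{-n}o$ with $\beta\in E_u$. By (a), its projection to $e$ is close to that of $e'$, or to that of $\beta^{-n}o$. By (b) this projection is bounded, unless a power of $\beta$ preserves $e$. In that case, after passing to a power, (a) shows that it is close to $[\beta]_np$ for some $p\in e$. In all cases the projection is close to a flow line of $G_e$.

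It follows that $\dd_u(x_n,y_n)$ is zero or, up to bounded error, the distance between two flow lines of the surface group. Such distances have PolExp growth \cite[\S4.3]{CHHL}. It also follows that, if $t$ fixes $r\in V_1$ and $x$ is anchored, then $\rho_r(x)$ is a line of $G_r$ with drift groups in $\cP$. With Lemma \ref{rigid}, this proves (S4).

Lemma \ref{sum} gives (Distances), and (Classes) for loxodromic elements. Elliptic elements are handled by Lemma \ref{rigid} and by Nielsen--Thurston theory.

For (Gates), let $P\le G_r$ be a nontrivial member normalized by $t$, so that $t$ fixes $r$. Then $\pi_P\approx\pi_P\circ\rho_r$. The image under $\rho_r$ of a loxodromic flow line is close to that of an anchored one. So $\rho_r(x)$ is always a line of $G_r$, and Lemma \ref{rigid} applies.
\end{proof}

\part{Free products}\label{infends}

\section{Growth in free products}

We can now complete the proof of Theorem \ref{induct}. Let $\cP$ be the family given by Lemma \ref{canonical}, and let $G=G_1*\dots*G_q*F$ be the Grushko decomposition relative to $\cP$, with $F$ free. After passing to a power, $\varphi$ preserves the conjugacy class of each $G_j$.

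Each $G_j$ is malnormal and convex-cocompact. Either it is cyclic or of smaller rank, or Theorem \ref{one} applies to it and to the members that it contains. So the conclusions of Theorem \ref{induct} hold in $G_j$, for drift groups and subgroups $P$ in $\cP$. In particular, conjugacy classes and double palangres of $G_j$ have PolExp growth under every power of the induced automorphism. This is the property called \emph{total PolExp growth} in \cite{CHHL}.

We use two results about a torsion-free group $H=G_1*\dots*G_q*F'$, with $F'$ free of finite rank, and an automorphism $\psi$ preserving the conjugacy class of each $G_j$.
\begin{itemize}
\item Suppose that, for each automorphism of $H$, the periodic elements have bounded period. Then a power of $\psi$ is represented by a completely split train track map, or CT. This is \cite[Theorem A and Proposition 5.7]{Lym}, as explained in the proof of \cite[Theorem 7.1]{CHHL}.
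\item If $\psi$ is represented by a CT and has total PolExp growth on each $G_j$, then every conjugacy class of $H$ has PolExp growth \cite[Theorem 8.1]{CHHL}.
\end{itemize}

The hypothesis on periods holds when $H$ is special. Indeed, $H$ is linear, and the condition that an endomorphism fixes a given element is algebraic in the images of the generators. By Hilbert's basis theorem, an endomorphism fixing a suitable finite set of periodic elements fixes all of them. Taking $H=G$ proves (Classes).

\paragraph{Flow lines.}
Let $\alpha=gt$ and $\beta=h^{-1}t$. As in \cite{CHHL}, extend $\varphi$ to the special group $H=G*\langle s_1,s_2\rangle$ by $s_1\mapsto s_1g$ and $s_2\mapsto hs_2$. Then $\varphi^n(s_1s_2)=s_1\alpha^n\beta^{-n}s_2$. So the distance between two flow lines has PolExp growth.

Now let $K$ be a conjugate of some $G_j$ which is normalized by $t$. We claim that, after passing to a power, $\pi_K([\beta])$ is close to a flow line of $K$.

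Represent a power of the extended automorphism by a CT, and let $v$ be the vertex of its Bass--Serre tree fixed by $K$. We have $\varphi^n(s_2)=[\beta]_ns_2$. For large $n$, the path from $v$ to $\varphi^n(s_2)v$ is completely split. Write its first edge as $k_ne_n$, where $k_n\in K$ and $e_n$ belongs to a fixed finite set of orbit representatives. Then $k_{n+1}=\varphi(k_n)m_n$, where $m_n\in K$ depends only on the first term of the splitting. The sequence $m_n$ is eventually periodic, as shown in \cite[\S8.2]{CHHL}.

On each residue class, $k_n$ is therefore close to a flow line of $K$. Up to bounded error, $k_n$ is the nearest-point projection of $[\beta]_ns_2$ to $K$, and hence also that of $[\beta]_n$. This proves the claim.

\paragraph{Arbitrary lines.}
Let $x_n=[\alpha]_na_n$ be a basic line whose drift group $Z$ is nontrivial. Then $Z$ lies in a conjugate $K'$ of some $G_j$. By malnormality $\alpha$ normalizes $K'$, and $x_n\in[\alpha]_nK'$.

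Let $K$ be as above. If $K'=K$, then $x$ is a line of $K$. Otherwise the cosets $[\alpha]_nK'$ have bounded projections to $K$, so $\pi_K(x)\approx\pi_K([\alpha])$. Thus $\pi_K(x)$ is always a line of $K$. Every nontrivial member $P$ normalized by $t$ lies in such a $K$, and $\pi_P\approx\pi_P\circ\pi_K$. This proves (Gates).

For (Distances), let $x,y$ be basic lines, with $x$ as above. Change $t$ so that $t=\alpha$. Then $x$ is a line of $K'$. If $y$ is also a line of $K'$, we are done. Otherwise, after passing to a power, $x'=\pi_{K'}(y)$ is close to a flow line, and
\[\dd(x_n,y_n)=\dd(x_n,x'_n)+\dd(x'_n,y_n)+O(1).\]
The first term is a distance between two lines of $K'$. This reduces the problem to the case where $x$ is a flow line. Exchanging the roles of $x$ and $y$, we reduce further to two flow lines, which were treated above.

Hence $(G,\cP)$ is good. By Lemma \ref{canonical} and Proposition \ref{reducible}, this completes the induction, and with it the proofs of Theorems \ref{induct} and \ref{main}. \qed

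\part{Further results}\label{partfurther}

\section{Virtually special groups and finiteness}\label{further}

\begin{prop}\label{virtual}
Let $G$ be virtually special and $\varphi\in\Aut(G)$. Then double palangres, and all sequences $|\varphi^n(g)|$, have PolExp growth. If $G$ acts geometrically on a CAT(0) space, then so do all sequences $\|\varphi^n(g)\|$.
\end{prop}

\begin{proof}
Let $G_0$ be a characteristic special subgroup of finite index. Any two elements $\alpha,\beta$ of the same positive degree have powers $\alpha^k,\beta^k$ in the mapping torus of $G_0$. So Theorem \ref{main} applies to $|\alpha^n\beta^{-n}|$ along the multiples of $k$, and consecutive terms of this sequence are comparable. For elements, use $\varphi^n(g)=t^n(gtg^{-1})^{-n}g$.

In a CAT(0) group, conjugacy length is comparable to translation length. Hence $\|\varphi^n(g)\|\asymp\|\varphi^n(g^m)\|$, where $m=[G:G_0]$ and the right-hand side may be computed in $G_0$.
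\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We use \cite[Theorem B]{Fio}, together with its extension to right-angled Coxeter groups given in the same paper. It provides an integer $D$ and finitely many numbers $\lambda_i>1$ such that every conjugacy class either grows like $n^d\lambda_i^n$ with $d\le D$, or is eventually bounded by $n^D$. In the second case, Theorem \ref{main} or Proposition \ref{virtual} shows that the class grows like $n^d$ for an integer $d\le D$.
\end{proof}

\begin{rema}
We expect the number of growth rates to be finite for every automorphism of a special group. Our proof does not show this, because the CT used for a double palangre of a free product depends on that palangre.
\end{rema}

\end{document}
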